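\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\s}{\wedge}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fil}{fil}

\title[Parabolas and the vanishing curve]{Parabolas in the tmf-resolution and the Adams--Novikov vanishing curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beaudry, Behrens, Bhattacharya, Culver, and Xu predicted that a failure of the height 2 telescope conjecture would appear in the $\tmf$-resolution of a type 2 complex $Z$ as unbounded $v_2$-torsion arranged along parabolas. We prove that, at every prime and for every type 2 complex, a $v_2$-periodic family which vanishes $E(2)$-locally has filtration at least a constant times the square root of its stem. It follows that the Adams--Novikov $E_\infty$ vanishing curve for connective spectra grows at least like $\sqrt n$, which is the exponent conjectured by Hopkins and Smith for the sphere. We also show that every finite page $E_r$, $r\ge2$, of the $\tmf$-resolution of $Z$ has unbounded $v_2$-torsion, and that some finite page has a vanishing line of slope $1/14$. This slope is optimal. The known slope was $1/11$ and the conjectured one was $1/13$.
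\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{The telescope conjecture and Adams filtration}

Let $X$ be a $p$-local finite spectrum of type 2, with $v_2$-self map $v$ and telescope $\wh X=v^{-1}X$. Write $L$ for $E(2)$-localization. Ravenel's telescope conjecture \cite{Rav84} asserted that
\[ \wh X\to LX \]
is an equivalence. Burklund, Hahn, Levy, and Schlank \cite{BHLS} showed that it is not, at any prime. Their proof goes through algebraic $K$-theory, and it leaves open where the discrepancy sits in an Adams spectral sequence.

For a spectrum $Y$, call $x\in\pi_*(Y\s X)$ \emph{periodic} if $v^kx\ne0$ for all $k$. Call it \emph{exotic} if it is periodic and maps to zero in $\pi_*L(Y\s X)$. Let $\fil_E$ denote filtration in the $E$-based Adams spectral sequence, or \emph{$E$-resolution}. Throughout the paper,
\[ E \text{ is } BP,\ BP\langle2\rangle, \text{ or (when $p=2$) } \tmf. \]
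A periodic class is exotic exactly when $\fil_E(v^kx)$ tends to infinity with $k$ (Lemma~\ref{lem:unbdd}). Our subject is the rate at which it does so.

\subsection*{The $\tmf$-resolution of $Z$}

At height 1, Mahowald \cite{Mah81} excluded exotic classes by playing a bound on $v_1$-torsion against a vanishing line. Beaudry, Behrens, Bhattacharya, Culver, and Xu \cite{BBBCX} examined both ingredients at height 2. They used the $\tmf$-resolution of a 2-local type 2 complex $Z$ with a $v_2^1$-self map, due to Bhattacharya and Egger \cite{BE}.

They found unbounded $v_2$-torsion on the first page of an auxiliary May--Ravenel spectral sequence, but could not decide whether it reaches the $E_2$-page of the $\tmf$-resolution. They proved that this $E_2$-page has a vanishing line of slope $1/11$, and conjectured that a later page has one of slope $1/13$ \cite[Sec.~9.4]{BBBCX}. Adapting conjectures of Mahowald, Ravenel, and Shick \cite{MRS}, they also predicted that exotic families follow sideways parabolas
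\[ t-s=\tfrac4M s^2-3s+6,\qquad M\in\ZZ[1/2]^{>0}, \]
in the $(t-s,s)$-plane \cite[Sec.~9.3]{BBBCX}.

\subsection*{Vanishing curves}

Let $g(n)$ be the largest Adams--Novikov filtration of a nonzero element of $\pi_iS$ with $i\le n$. Let $f(n)$ be the same maximum taken over all connective spectra. Hopkins and Smith showed that the nilpotence theorem has the quantitative form
\[ g(n)\le f(n)=o(n); \]
see \cite[Sec.~3]{Mat18} and \cite[App.~B]{BHS}. From heuristics about the telescope conjecture they conjectured that $g(n)=n^{1/2+o(1)}$; see \cite[Sec.~2]{Bur}. We know of no earlier lower bound for either function by a positive power of $n$. For $BP\langle2\rangle$, Burklund \cite[App.~B]{BHS} bounded the analog of $f(n)$ above by $n/|v_3|+o(n)$. That result concerns the $E_\infty$-page only.

\subsection*{Main results}

Our main theorem says that every exotic family climbs at least as fast as a parabola.

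\begin{namedtheorem}[Parabola theorem (Theorem~\ref{thm:parabola})]
Let $p$ be any prime, $X$ a type 2 complex, and $Y$ a bounded below spectrum. For every exotic $x\in\pi_*(Y\s X)$ there is a $c>0$ such that, for large $k$,
\[ c\sqrt k\ \le\ \fil_E(v^kx)\ =\ o(k). \]
\end{namedtheorem}

Its proof does not use \cite{BHLS}. That paper supplies exotic classes, and so leads to the next two results.

\begin{namedtheorem}[Vanishing curve theorem (Theorem~\ref{thm:curve})]
At every prime there is a $c>0$ with $f(n)\ge c\sqrt n$ for all large $n$. A single $v_2$-periodic family in a finite complex realizes this bound.
\end{namedtheorem}

\begin{namedtheorem}[Unbounded torsion theorem (Theorem~\ref{thm:torsion})]
For every $2\le r<\infty$, the $E_r$-page of the $\tmf$-resolution of $Z$ has $v_2$-torsion of unbounded order. There is a finite complex $W$ such that the same is true of the $E_\infty$-page for $W\s Z$.
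\end{namedtheorem}

Finally, we prove the vanishing line conjecture of \cite{BBBCX} with the best possible slope.

\begin{namedtheorem}[Vanishing line theorem (Theorem~\ref{thm:line})]
The $\tmf$-resolution of any 2-local type 2 complex has a vanishing line of slope $1/14$ on some finite page. No finite page has a vanishing line of smaller slope.
\end{namedtheorem}

The proof of the parabola theorem follows Mahowald's idea that short torsion forces a periodic family to climb. Here the torsion is unbounded, so we bound its order in terms of the bidegree. The constant in that bound determines the exponent of $k$, and a bound on an associated graded would not suffice. We therefore show that, for a small enough subgroup of the Morava stabilizer group, the May differentials of \cite[Sec.~6.3]{Rav86} and \cite[Sec.~6]{BBBCX} lift to exact cochain identities. Two further arguments pass from $BP\langle2\rangle$ to $BP$, and from one type 2 complex to all of them. Each costs only a constant factor in the stem.

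\subsection*{Future directions}

We do not prove the Hopkins--Smith lower bound for $g$ itself. For the sphere we obtain either classes of filtration at least $c\sqrt n$ or differentials of at least that length (Corollary~\ref{cor:sphere}). Likewise, our exotic classes lie in $W\s Z$, and we do not exhibit one in $Z$. We also do not improve $o(k)$ to $O(\sqrt k)$, which would complete the predicted picture.

\subsection*{Conventions}

\begin{itemize}
\item Spectra are $p$-local, $H_*$ is mod $p$ homology, and $D$ is Spanier--Whitehead duality.
\item $q=2p-2$, so that $|v_2|=q(p+1)$.
\item $B=BP\langle2\rangle$, $R=\FF_p[v_2]$, and $\Lambda$ is the exterior algebra on the Milnor primitives $Q_0,Q_1,Q_2$.
\item A finite spectrum is \emph{sparse} if its cells lie in dimensions divisible by $q$.
\item $C^*(\Gamma;M)$ is the normalized cobar complex of a comodule $M$ over a Hopf algebra $\Gamma$, and $H^*(\Gamma;M)$ is its cohomology.
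\end{itemize}

\subsection*{Organization of the paper}

Section~\ref{sec:background} collects the results we quote and constructs exotic classes. In Section~\ref{sec:goodevil} we separate the $B$-resolution into good and evil parts and build a test complex $V$. Section~\ref{sec:good} bounds the torsion in the $E_2$-page for $V$. Section~\ref{sec:compare} compares $B$-filtration with $BP$-filtration. The parabola and vanishing curve theorems are proved in Section~\ref{sec:parabola}, and the other two theorems in Section~\ref{sec:tmf}.

\section{Background}\label{sec:background}

\subsection{Self-maps}

A type 2 complex $X$ has a $v_2$-self map $v\colon\Sigma^dX\to X$, with $d=e|v_2|$, such that $1\s v$ is multiplication by $v_2^e$ on $N\s X$ for every $BP$-module spectrum $N$. Any two $v_2$-self maps of $X$ have a common iterate \cite{HS}, \cite[Sec.~4]{HSt}. Our theorems are unaffected by iterating $v$, so we always take $v$ of this kind.

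\begin{lem}\label{lem:nil}
Let $\gamma\colon K\to S$ be a map of finite spectra with $K(2)_*\gamma=0$. Then $\gamma^{\s m}\s v^m$ is null for some $m$.
\end{lem}

\begin{proof}
Regard $v$ as an element of $\pi_d(DX\s X)$. Then $\gamma\s v\colon\Sigma^dK\to DX\s X$ is zero on $K(n)_*$ for all $0\le n\le\infty$. It is therefore smash nilpotent \cite[Thm.~3]{HS}. Now multiply in the ring $DX\s X$.
\end{proof}

\subsection{Adams towers}

Let $\br E$ be the fiber of $S\to E$, and let $G_s^E$ be the cofiber of $\br E^{s}\to S$, where powers are smash powers. The $E$-resolution of a spectrum $U$ comes from the tower $F_s=\br E^s\s U$, and has $E_1^{s,t}=\pi_{t-s}(E\s F_s)$. A class has filtration at least $s$ if it lifts to $F_s$. The following restates the definition of $E_r$, for $s\ge r-1$.

\begin{lem}\label{lem:jump}
If $y\in\pi_*F_s$ has zero image in $E_r^{s,*}$, then some $y'\in\pi_*F_{s+1}$ has the same image as $y$ in $\pi_*F_{s-r+1}$.
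\end{lem}

At $p=2$ there is a ring map $\tmf\to\tmf_1(3)$, and a connective finite complex $\Phi$ with even cells such that $\tmf\s\Phi\simeq\tmf_1(3)$ \cite{Mat16}. The ring $\tmf_1(3)$ is complex oriented and has the cohomology of $B$ \cite{LN}. By \cite{AL}, it is equivalent to $B$ after 2-completion, and we may rescale the equivalence to preserve units. Hence $\tmf_1(3)$ and $B$ give the same tower on $Y\s X$.

By the thick subcategory theorem, $\tmf$ lies in the thick subcategory generated by $\tmf_1(3)$. So $\br{BP}^{\,r_0}\to S\to\tmf$ is null for some $r_0$. On $\pi_*(Y\s X)$ we therefore have
\begin{equation}\label{eq:fils}
\fil_{BP}\le\fil_B,\qquad \lfloor\fil_{BP}/r_0\rfloor\le\fil_{\tmf}\le\fil_B.
\end{equation}

\subsection{Exotic classes}

The functor $L$ is smashing, and $LS$ lies in the thick ideal generated by $E(2)$ \cite[Ch.~8]{Rav92}, \cite[Thm.~5.3]{HSa}. Fix $s_0$ such that $\br B^{s_0}\to S\to LS$ is null. Then $\br E^{s_0}\s X\to LX$ is null for each $E$, and so is $\br E^{s_0}\s\wh X\to LX$.

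The spectrum $E\s\wh X$ is $E(2)$-local. For $B$ it is $E(2)\s X$. For $BP$ it is $v_2^{-1}BP\s X$, and the ring $v_2^{-1}BP$ is Bousfield equivalent to $E(2)$ \cite{Rav84}. The case of $\tmf$ follows from that of $\tmf_1(3)$. Consequently $G_s^E\s Y\s\wh X$ is $E(2)$-local for every $Y$ and $s$.

\begin{lem}\label{lem:unbdd}
A class $x\in\pi_*(Y\s X)$ maps to zero in $\pi_*L(Y\s X)$ if and only if $\fil_E(v^kx)\to\infty$.
\end{lem}

\begin{proof}
If $x$ dies in $L(Y\s X)$, then it dies in $G_s^E\s Y\s\wh X$. So some $v^kx$ dies in $G^E_s\s Y\s X$. Conversely, a class of filtration at least $s_0$ dies in $L(Y\s X)$, where $v$ is invertible.
\end{proof}

\begin{lem}\label{lem:exist}
For every type 2 complex $X$ there is an exotic class in $\pi_*(\br E^{s_0}\s X)$. There is also one in $\pi_*(W\s X)$ for some finite $W$.
\end{lem}

\begin{proof}
Let $J$ be the fiber of $S\to LS$. By \cite[Thm.~A]{BHLS} and the thick subcategory theorem, $J\s\wh X\ne0$. The map $\varepsilon\colon\br E^{s_0}\s\wh X\to\wh X$ lifts to a map $\rho$ into $J\s\wh X$. The cofiber of $\varepsilon$ is $E(2)$-local, so $J\s\varepsilon$ is an equivalence. Since $J\s J\simeq J$, so is $J\s\rho$. Thus the composite
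\[ J\s\br E^{s_0}\s\wh X\to\br E^{s_0}\s\wh X\xrightarrow{\rho}J\s\wh X \]
is an equivalence, and its first map is nonzero on homotopy. A $v$-power multiple of a nonzero class in the image of that map comes from an exotic class of $\br E^{s_0}\s X$. This class comes from $W\s X$, and dies in $L(W\s X)$, for a large enough skeleton $W$ of $\br E^{s_0}$.
\end{proof}

\section{The good and evil complexes for $BP\langle2\rangle$}\label{sec:goodevil}

The image of $BP_*BP$ in the Morava stabilizer algebra $\Sigma(2)$ is the Hopf algebra
\[ \sigma=R[t_1,t_2,\dots]/(t_i^{p^2}-v_2^{p^i-1}t_i) \]
over $R$ \cite[Sec.~6.1]{Rav86}. For a spectrum $U$, write $M(U)$ for the $\sigma$-comodule $R\otimes_{BP_*}BP_*U$. In this section we relate the $B$-resolution of suitable $U$ to $C^*(\sigma;M(U))$.

\subsection{Admissible complexes}

Call a nonzero finite spectrum $U$ \emph{admissible} if $H_*U$ is free over the exterior algebra on $Q_0$ and $Q_1$, the operation $Q_2$ acts as zero, and $M_0(U):=Q_0Q_1H_*U$ lies in degrees divisible by $q$. This property is preserved by smashing with nonzero sparse spectra.

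For admissible $U$, the classical Adams spectral sequence for $BP_*U$ has $E_2$-page $\FF_p[v_2,v_3,\dots]\otimes M_0(U)$, and it collapses. So $U$ has type 2, and $\FF_p\otimes_{BP_*}BP_*U=M_0(U)$.

Let $\mc V$ be the $v_2$-power torsion in the $E_1$-page of the $B$-resolution of $U$. It is a subcomplex, because $d_1$ commutes with $v$. As in \cite{BBBCX}, we call $\mc V$ the \emph{evil complex} and $\mc C=E_1/\mc V$ the \emph{good complex}.

Put $N^s=H_*(\br B^s\s U)$, and consider the classical Adams spectral sequences
\begin{equation}\label{eq:ass}
\Ext_\Lambda^{a}(\FF_p,N^s)\Rightarrow\pi_*(B\s\br B^s\s U)=E_1^{s,*}.
\end{equation}
Their zero lines $\mc P^s\subset N^s$ form a complex $\mc P$. Let $\mc P_0^s=Q_0Q_1Q_2N^s$. The next argument is adapted from \cite[Sec.~3]{BBBCX}.

\begin{prop}\label{prop:goodevil}
Let $U$ be admissible.
\begin{enumerate}
\item The spectral sequences \eqref{eq:ass} collapse.
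\item We have $v_2\mc V=0$, and $E_1\to\mc P$ maps $\mc V$ isomorphically onto $\mc P_0$.
\item There is an isomorphism of complexes $\mc P/\mc P_0\cong C^*(\sigma/v_2;M_0(U))$.
\item If $BP_*U$ is free over $BP_*/(p,v_1)$, then $\mc C\cong C^*(\sigma;M(U))$, with $v$ acting as $v_2^e$.
\end{enumerate}
\end{prop}

\begin{proof}
By change of rings, the $E_2$-page of \eqref{eq:ass} is the tensor product of $M_0(U)$ with $\Ext$ of $H_*\br B^s$ over the exterior algebra on $Q_2$. Its $v_2$-torsion is $\mc P_0^s$, which lies in filtration zero. The quotient is $R$-free on the tensor product of $M_0(U)$ with the $Q_2$-homology of $H_*\br B^s$.

As a module over $H_*BP=\FF_p[t_1,t_2,\dots]$, the homology $H_*B$ is exterior on classes $\tau_{i+2}$ for $i\ge1$, and $Q_2\tau_{i+2}=\pm t_i^{p^2}$. So its $Q_2$-homology is $\sigma/v_2$. Let $\Omega$ be the $E_1$-page of the $BP$-resolution of $U$, which is the cobar complex of $BP_*U$. It follows that $\Omega\to\mc P/\mc P_0$ is onto.

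The generators of the free quotient are therefore permanent cycles. Classes of $\mc P_0$ are permanent cycles too, since positive filtrations have no $v_2$-torsion. This proves (1).

Let $I\subset E_1$ be the image of $\Omega$, and let $\mc F^a\subset E_1$ be the classical Adams filtration, which is finite in each degree. By (1), $\mc F^a=v_2^aI$ for $a\ge1$, and $v_2$ is injective on $\mc F^1$. Thus $\mc V\cap\mc F^1=0$. This gives $v_2\mc V=0$ and an injection $\mc V\to\mc P_0$. If $x$ is detected in $\mc P_0$, then $v_2x=v_2^2y$ for some $y$, so $x-v_2y\in\mc V$. This proves (2). Similarly $v_2E_1\subset v_2I$, so $E_1=I+\mc V$.

The chain map $\Omega\to\mc P/\mc P_0$ is reduction modulo $(p,v_1,v_2,\dots)$ and modulo the $t_i^{p^2}$. This proves (3).

For (4), the towers of $\wh U$ based on $B$ and on $E(2)$ agree, because $B\s\wh U\simeq E(2)\s\wh U$. Hence $v^{-1}E_1=C^*(\Sigma(2);v_2^{-1}M(U))$. The complex $\mc C$ embeds in this one. Since $E_1=I+\mc V$, its image is that of $\Omega$, which is $C^*(\sigma;M(U))$.
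\end{proof}

\subsection{A test complex}

Let $\sigma_3\subset\sigma$ be the sub-Hopf algebra generated by $t_1,t_2,t_3$, and put
\[ \Gamma=\sigma/(t_1,t_2,t_3). \]
The following construction is a variant of Jeff Smith's \cite[App.~C]{Rav92}.

\begin{lem}\label{lem:T}
There is a sparse spectrum $T$, with bottom cell in dimension $0$, such that $M(T)$ is a sum of suspensions of $\sigma_3$.
\end{lem}

\begin{proof}
Let $K$ be the $|t_3|$-skeleton of $BP$, and let $n=\dim H_*K$. For degree reasons $M(K)$ is a $\sigma_3$-comodule. The unipotent group scheme $G=\operatorname{Spec}(\sigma_3/v_2)$ acts faithfully on $H_*K$, since $t_1,t_2,t_3$ occur as matrix coefficients. As $t_i^{p^2}=0$ in $\sigma_3/v_2$, it embeds in the second Frobenius kernel of $SL_n$.

Let $St$ be the simple $GL_n$-module of highest weight $\lambda=(p^2-1)(n-1,\dots,1,0)$, the second Steinberg module. It is a tilting module, and it is injective over the second Frobenius kernel \cite[II.3.19, II.10.2]{Jan}. Hence it is injective over $G$.

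Every indecomposable tilting module whose highest weight is a $p$-regular partition of $k$ is a summand of the $k$th tensor power of the standard representation \cite[Sec.~4]{Erd}. So $St$ is a summand of $(H_*K)^{\otimes k}$ for $k=|\lambda|$. The algebra $\FF_p[\Sigma_k]$ surjects onto the $GL_n$-endomorphisms of this tensor power \cite{DP}. Thus $St$ is the image of an idempotent of $\FF_p[\Sigma_k]$. This idempotent lifts to $\ZZ_{(p)}[\Sigma_k]$, because $\mathbb Q$ is a splitting field for $\Sigma_k$.

Let $T$ be the corresponding summand of $K^{\s k}$, shifted to begin in dimension $0$. Then $M(T)$ is an $R$-free $\sigma_3$-comodule. Its reduction $H_*T$ is injective, and hence cofree, over the connected Hopf algebra $\sigma_3/v_2$. Lift a projection onto its cogenerators to an $R$-linear map $M(T)\to N$ with $N$ free. The induced comodule map $M(T)\to\sigma_3\otimes_RN$ is an isomorphism modulo $v_2$, so it is an isomorphism.
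\end{proof}

For $p$ odd, let $V_0$ be the Smith--Toda complex $V(1)$. For $p=2$, let $V_0$ be a Davis--Mahowald complex with cohomology $A(1)$ \cite{DM}. In either case $V_0$ is admissible, and $M_0(V_0)$ lies in degrees less than $|v_2|-|v_1|$. The positive Adams filtration of $BP_*V_0$ begins in degree $|v_2|$, so $p$ and $v_1$ kill the generators. Thus $BP_*V_0$ is free over $BP_*/(p,v_1)$. Define
\[ V=V_0\s T, \]
and let $\iota\colon S\to V$ be a bottom cell.

The map $\iota$ is nonzero on $K(2)$-homology. Indeed, it is nonzero in $E(2)_*V$. That module is even and killed by $p$ and $v_1$, so it injects into $K(2)_*V$.

Since $\sigma_3=\sigma\,\square_\Gamma R$, Proposition~\ref{prop:goodevil}(4) and change of rings give the following.

\begin{cor}\label{cor:Gamma}
If $W$ is sparse, then the good complex of $W\s V$ lies in internal degrees divisible by $q$. Its cohomology is $H^*(\Gamma;M)$ for a comodule $M$ which is finite free over $R$.
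\end{cor}

\section{Torsion in the cohomology of the good complex}\label{sec:good}

We first compute $H^*(\Gamma;R)$ exactly, and then allow coefficients.

\subsection{Two coboundaries}

Let $\theta(\alpha,\beta)=(\alpha^p+\beta^p-(\alpha+\beta)^p)/p$, and put $b_{i,j}=-\theta(t_i\otimes1,1\otimes t_i)^{p^j}$.

\begin{lem}\label{lem:cob}
The elements $t_4,t_5\in\Gamma$ are primitive. For $i\ge4$ there are cocycles $x_{i,0},x_{i,1}\in C^2(\Gamma;R)$, with $x_{i,j}\equiv b_{i,j}$ modulo $v_2$, such that
\[ d[t_{i+2}^p]=v_2^{p^{i+1}}x_{i,0},\qquad d[t_{i+2}]=v_2\,x_{i,1}. \]
\end{lem}

\begin{proof}
Set $v_2=1$ and extend scalars to $\FF_{p^2}$. Then $\Gamma$ becomes the ring of continuous functions on the group of elements $1+\sum_{i\ge4}[\alpha_i]\Pi^i$, with $t_i=\alpha_i\in\FF_{p^2}$ \cite[Sec.~6.2]{Rav86}. Here brackets denote Teichm\"uller lifts, $\Pi^2=p$, and $\Pi[\alpha]=[\alpha^p]\Pi$. The coproduct of $t_n$ becomes the function $\gamma_n$ defined by
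\[ \sum_n[\gamma_n]\Pi^n=\sum_{(i,j)\ne(0,0)}[z_{ij}]\Pi^{i+j},\qquad z_{ij}=\alpha_i\beta_j^{p^i}, \]
where $i,j\in\{0,4,5,\dots\}$ and $\alpha_0=\beta_0=1$. Call $i+j$ the \emph{level} of $z_{ij}$. Call $z_{ij}$ \emph{pure} if $ij=0$, and \emph{mixed} otherwise.

Treat even and odd levels separately. Since the Witt addition polynomials are isobaric, $\gamma_n$ is a linear combination of monomials $\prod z^{e_z}$. In each of these, every $z$ has level $n-2k$ for some $k\ge0$, the number $p^ke_z$ is a positive integer, and $\sum e_z=1$. For $n=4,5$ this gives $\gamma_n=\alpha_n+\beta_n$. Assume from now on that $n\ge6$.

Give $\alpha_i$ and $\beta_i$ weight $p^i-1$. Let $\|\phi\|$ be the least weight of a polynomial representing the function $\phi$. It is attained by the representative with all exponents less than $p^2$. If $z$ has level $\ell$, then $\|z^{p^l}\|\le p(p^\ell-1)$ for every integer $l$. If $z$ is pure, then $\|z\|=p^\ell-1$. If $z$ is mixed, then
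\[ \|z^{p^l}\|\le p(2p^{\ell-4}-2)<p^{\ell-2}-1. \]

Put $w=p(p^{n-2}-1)$. A factor $z^{pe_z}$ of a monomial of $\gamma_n^p$ is a product of $p^ke_z$ copies of $z^{p^{1-k}}$. Its weight is therefore
\begin{itemize}
\item at most $e_zw$, if $k=1$ and $z$ is pure;
\item less than $e_zw$, if $k\le1$ and $z$ is mixed;
\item at most $e_zp^{k+1}(p^{n-2k}-1)<e_zw$, if $k\ge2$.
\end{itemize}
A factor with $k=0$ is the entire monomial. So every monomial has weight less than $w$, unless it involves only pure terms of levels $n$ and $n-2$. Those monomials are found by setting all other $z$ equal to zero in the Witt polynomial. We obtain
\[ \gamma_n^p=\alpha_n^p+\beta_n^p+\theta(\alpha_{n-2},\beta_{n-2})+\phi,\qquad\|\phi\|<w. \]
Raising to the $p$th power gives
\[ \gamma_n=\alpha_n+\beta_n+\theta(\alpha_{n-2},\beta_{n-2})^p+\phi^p,\qquad\|\phi^p\|<pw. \]
The $\theta$ terms have all exponents less than $p^2$, and they have weights $w$ and $pw$ respectively.

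Now restore the grading. In an element of degree $2m$, a monomial of weight $w'$ carries the coefficient $v_2^{(m-w')/(p^2-1)}$. For the two $\theta$ terms this coefficient is $v_2^{p^{n-1}}$ and $v_2$. It is a strictly higher power of $v_2$ for the terms of $\phi$ and $\phi^p$ respectively. Taking $i=n-2$ gives the stated formulas. The $x_{i,j}$ are cocycles because the cobar complex has no $v_2$-torsion.
\end{proof}

\subsection{A Koszul model}

Put $u_{i,0}=[t_{i+2}^p]$ and $u_{i,1}=[t_{i+2}]$. Let $\mc K_{i,j}$ be the free $R$-module on symbols $x_{i,j}^k$ and $u_{i,j}x_{i,j}^k$ for $k\ge0$, with the differential dictated by Lemma~\ref{lem:cob}. Let $\mc K=\bigotimes_{i\ge4,\,j\in\{0,1\}}\mc K_{i,j}$ and $P=H^*(\mc K)$. Let $\mc L$ be the free $R$-module on the sixteen square-free monomials in $[t_4],[t_4^p],[t_5],[t_5^p]$, with zero differential.

\begin{prop}\label{prop:koszul}
Multiplying cochains in a fixed order induces an isomorphism $P\otimes_R\mc L\cong H^*(\Gamma;R)$. If $a$ is a power of $p$, $s>0$, and $t<ps(a-1)$, then $v_2^aP^{s,t}=0$.
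\end{prop}

\begin{proof}
Multiplication is a chain map $\mc K\otimes_R\mc L\to C^*(\Gamma;R)$. By Lemma~\ref{lem:cob}, the generators of $\Gamma/v_2=\FF_p[t_4,t_5,\dots]/(t_i^{p^2})$ are primitive. Its cohomology has a basis of monomials in the $[t_i^{p^j}]$ and the $b_{i,j}$, for $j\in\{0,1\}$, which are square-free in the former. So our map is a quasi-isomorphism modulo $v_2$. Both sides are $R$-free and bounded below, so it is a quasi-isomorphism.

The complex $\mc K$ is a direct sum of tensor products of the two-term complexes
\[ R\{u_{i,j}x_{i,j}^{k_{i,j}-1}\}\to R\{x_{i,j}^{k_{i,j}}\},\qquad k_{i,j}>0. \]
Consider a summand which contributes to $P^{s,t}$, and let $i$ be the least first index occurring in it. Its cohomology is killed by $v_2^{p^{i+1}}$. With $k$ the sum of its exponents $k_{i',j}$, we have $s\le2k$ and $t\ge2kp(p^i-1)\ge ps(p^i-1)$. The hypothesis forces $p^i<a$, and so $p^{i+1}\le a$.
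\end{proof}

\subsection{Coefficients}

Call a map of $R$-modules an \emph{isogeny} if a single power of $v_2$ kills its kernel and cokernel. A \emph{lattice} in a graded $R$-module is a finitely generated graded submodule which becomes the whole module once $v_2$ is inverted.

\begin{lem}\label{lem:isogeny}
Let $M$ be a $\Gamma$-comodule which is finite free over $R$. Then $H^*(\Gamma;M)$ has a lattice. For any lattice $\mc D$, multiplication $P\otimes_R\mc D\to H^*(\Gamma;M)$ is an isogeny.
\end{lem}

\begin{proof}
Two lattices are isogenous to their sum, so the choice of $\mc D$ is immaterial. In rank one take $\mc D=\mc L$, and note that $v_2^{-1}P=v_2^{-1}R$.

In general a basis element of least degree is primitive. This gives an exact sequence $0\to M'\to M\to M''\to0$ with $M'$ and $M''$ free of smaller rank. By induction, $v_2^{-1}H^*(\Gamma;M)$ has finite rank, so there is a lattice.

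Choose lattices $\mc D',\mc D,\mc D''$, and enlarge each by the image of the preceding one in the long exact sequence. They now form a periodic complex of finitely generated modules which is exact after inverting $v_2$. Some power of $v_2$ is null-homotopic on this complex, and hence also on its tensor product with $P$. That tensor product maps to the long exact sequence. Apply the five lemma modulo the Serre class of modules killed by a power of $v_2$.
\end{proof}

\begin{prop}\label{prop:bound}
Let $W$ be sparse, and consider the $B$-resolution of $W\s V$. There is a constant $c$ with the following properties.
\begin{enumerate}
\item If $q\nmid t$, then $vE_2^{s,t}=0$.
\item If $a$ is a power of $p$, $s>c$, and $t+c<p(s-c)(a-1)$, then $E_2^{s,t}$ is killed by an iterate of $v$ of degree at most $(a+c)|v_2|$.
\end{enumerate}
\end{prop}

\begin{proof}
In the exact sequence $H^{s,t}(\mc V)\to E_2^{s,t}\to H^{s,t}(\mc C)$, the first group is killed by $v$. Corollary~\ref{cor:Gamma} gives (1), and identifies the third group with $H^{s,t}(\Gamma;M)$.

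By Lemma~\ref{lem:isogeny}, a fixed power of $v_2$ carries any element of this group to a sum $\sum\pi_i\delta_i$. Here the $\delta_i$ belong to a fixed finite set, and each $\pi_i\in P$ has bidegree within a bounded distance of $(s,t)$. For $c$ large, Proposition~\ref{prop:koszul} gives $v_2^a\pi_i=0$.
\end{proof}

\section{Comparison of Adams filtrations}\label{sec:compare}

The inequality $\fil_{BP}\le\fil_B$ can be reversed at the price of a linear number of multiplications by $v$.

\subsection{A spectrum with linearly bounded torsion}

We use an $A_\infty$-structure on $BP$ \cite{BM}. The monomials $t^I\in BP_*B$ with all exponents less than $p^2$ define a map of $BP$-modules, whose fiber we call $Q$:
\[ Q\to\bigvee_I\Sigma^{|t^I|}BP\to BP\s B. \]
The unit $S\to BP\s B$ is null on $\br B$. Projecting onto the summand $t^I=1$, we see that
\begin{equation}\label{eq:factor}
\br B\to S\to BP\quad\text{factors through }Q.
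\end{equation}

\begin{lem}\label{lem:linear}
For each finite $X$ of type at least 2 there is a $\kappa$ with the following property. Every map to $Q\s X$ from a finite spectrum of dimension at most $N$, where $N\ge1$, is killed by $v_2^{\kappa N}$.
\end{lem}

\begin{proof}
The class of $X$ with this property is closed under suspensions and retracts. It is also closed under extensions $X'\to X\to X''$. Indeed, after $O(N)$ multiplications by $v_2$ a map lifts to $Q\s X'$, and its source still has dimension $O(N)$. By the thick subcategory theorem we may take $X=V_0$.

The span of the $t^I$ in $H_*B$ carries all of its $Q_2$-homology, so the quotient $H'$ is $Q_2$-acyclic. The classical Adams $E_2$-page of $\Sigma Q\s V_0$ is $\Ext$ of $H'\otimes H_*V_0$ over the exterior algebra on all the $Q_i$. This module is connective and $\Lambda$-free, so only $Q_3,Q_4,\dots$ contribute to $\Ext$.

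If $K$ has dimension at most $N$, it follows that the $E_2$-page of $Q\s V_0\s DK$ vanishes in filtration $a$ below stem $a|v_3|-N-1$. A class in $\pi_0$ multiplied by $v_2^k$ has filtration at least $k$ and lies in stem $k|v_2|$. It is zero once $k(|v_3|-|v_2|)>N+1$.
\end{proof}

\subsection{The comparison}

\begin{prop}\label{prop:compare}
Let $X$ have type 2 and let $Y$ be bounded below. There is a $C$ such that
\[ \fil_{BP}(v^{Cn}x)\ge\fil_B(x) \]
for all $n\ge1$ and all $x\in\pi_n(Y\s X)$.
\end{prop}

\begin{proof}
We work in the $\infty$-category of sequences of spectra $A_0\to A_1\to\cdots$, with the Day convolution $\otimes$. Let $X_\bullet$ be the sequence $X_j=\Sigma^{-jd}X$ with maps $v$. Let $\mc H_\bullet$ be the internal mapping object from $X_\bullet$ to $Q\s X_\bullet$. There are fiber sequences, natural in $j$,
\[ \mc H_j\to\prod_{i\ge0}\Sigma^{-jd}Q\s DX\s X\to\prod_{i\ge0}\Sigma^{-(j+1)d}Q\s DX\s X. \]
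On each factor the transition from $j$ to $j+1$ is multiplication by $v_2^e$. Apply Lemma~\ref{lem:linear} to the first product, and then to the desuspension of the second. We obtain an integer $\kappa\ge1$ such that any map to $\mc H_j$ from a finite spectrum of dimension at most $N$ becomes null in $\mc H_{\kappa(N+j)}$.

The map $\br B\to Q$ of \eqref{eq:factor} induces $\br B\to\mc H_0$. Give $\br B$ a cell structure of finite type with cells in positive dimensions. Put $\lambda=2\kappa$, and let $K_k$ be the $\lambda^k$-skeleton of $\br B$.

We construct compatible null-homotopies of the maps $K_k\to\mc H_{\lambda^{k+1}}$. One exists for $k=0$, because $\kappa\le\lambda$. The null-homotopy on $K_{k-1}$ defines a map $K_k/K_{k-1}\to\mc H_{\lambda^k}$. This map becomes null at index $\kappa(\lambda^k+\lambda^k)=\lambda^{k+1}$, which extends the null-homotopy over $K_k$.

Filter $\br B$ by letting $K_k$ enter at index $\lambda^{k+1}$, and call the result $\br B_\bullet$. We have shown that $\br B_\bullet\to\mc H_\bullet$ is null. By adjunction and \eqref{eq:factor}, the composite $\br B_\bullet\otimes X_\bullet\to X_\bullet\to BP\s X_\bullet$ is null. Its first map thus lifts to $\br{BP}\s X_\bullet$. Applying this lift to one factor at a time gives maps
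\[ \br B_\bullet^{\otimes s}\otimes X_\bullet\to\br{BP}^s\s X_\bullet \]
over $X_\bullet$, for all $s$.

An $i$-cell of $\br B$ enters at index at most $\lambda^2i$. Hence the $N$-skeleton of $\br B^s$ enters $\br B_\bullet^{\otimes s}$ by index $\lambda^2N$, whatever the value of $s$. It follows that
\[ (\br B^s)^{(N)}\s X\to X\xrightarrow{v^{\lambda^2N}}\Sigma^{-\lambda^2Nd}X \]
has $BP$-filtration at least $s$. If $\fil_B(x)\ge s$, then $x$ lifts to $(\br B^s)^{(N)}\s Y\s X$, where $N-n$ depends only on the connectivity of $Y\s X$. The proposition follows.
\end{proof}

\begin{cor}\label{cor:sublinear}
If $Y$ is bounded below and $x\in\pi_*(Y\s X)$ is periodic, then $\fil_E(v^kx)=o(k)$.
\end{cor}

\begin{proof}
By \eqref{eq:fils} we may take $E=B$. Proposition~\ref{prop:compare} bounds $\fil_B(v^kx)$ by the $BP$-filtration of a nonzero class in a stem of size $O(k)$. Now use the Hopkins--Smith bound $f(n)=o(n)$.
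\end{proof}

\section{Parabolas}\label{sec:parabola}

\subsection{A recursion}

The exponent $2$ comes from the following elementary lemma.

\begin{lem}\label{lem:recursion}
Let $c\ge0$, and let $\tau_2,\tau_3,\dots$ be real numbers. Suppose that for every $j\ge2$ and every power $a$ of $p$,
\[ \tau_j\le pj(a-c)\quad\Longrightarrow\quad\tau_{j+1}\le\tau_j+(p+1)a+c. \]
Then $\tau_j\le Cj^2$ for some $C$.
\end{lem}

\begin{proof}
Put $j_0=2$ and $j_{k+1}=pj_k-1$, so that $p^k<j_k\le2p^k$. Choose a power $A$ of $p$ with $A\ge\tau_2$ and $A\ge2p(p+1)c$, and let $a_k=Ap^k$. We show by induction that $\tau_{j_k}\le j_ka_k$. This holds for $k=0$.

Given it for $k$, we claim that for $j_k\le j\le j_{k+1}$,
\[ \tau_j\le j_ka_k+(j-j_k)\big((p+1)a_k+c\big). \]
Since $j\le pj_k-1$, the right side is at most $pja_k-a_k+cj$. Since $(p+1)cj\le a_k$, this in turn is at most $pj(a_k-c)$. So the hypothesis applies with $a=a_k$, and carries the claim from $j$ to $j+1$.

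Thus $\tau_j\le pja_k\le pAj^2$ throughout the interval. In particular $\tau_{j_{k+1}}\le j_{k+1}a_{k+1}$.
\end{proof}

\subsection{Parabolas for the test complex}

\begin{prop}\label{prop:test}
Let $W$ be a suspension of a sparse spectrum, and suppose that $x\in\pi_*(W\s V)$ dies in $L(W\s V)$. There is a $C$ such that $\fil_{BP}(v^{Cs^2}x)\ge s$ for all $s\ge1$.
\end{prop}

\begin{proof}
We may assume that $W$ is sparse. By Proposition~\ref{prop:compare}, it is enough to treat $B$-filtration. Let $c$ be as in Proposition~\ref{prop:bound}. By Lemma~\ref{lem:unbdd}, some $v^kx$ lifts to a class $y_s\in\pi_*F_s$ with $s>c$.

Given $y_s$, let $t(s)$ be its stem plus $s$. Multiply $y_s$ by the least power of $v$ which kills $E_2^{s,t(s)}$, and apply Lemma~\ref{lem:jump} to obtain $y_{s+1}$. Each $y_s$ lifts a class $v^kx$, so we must show that $t(s)=O(s^2)$.

The sequence $t(s)$ is increasing, and $t(s+1)\equiv t(s)+1$ modulo $q$. Choose $s_1>c$ with $q\mid t(s_1)$, and put $\tau_j=t(s_1+qj)/q$. Of the $q$ steps from $\tau_j$ to $\tau_{j+1}$, all but the first need at most one multiplication by $v$, by Proposition~\ref{prop:bound}(1). Suppose that $q\tau_j+c<pqj(a-1)$. By Proposition~\ref{prop:bound}(2), the first step then raises the stem by at most $(a+c)q(p+1)$. Thus Lemma~\ref{lem:recursion} applies, with a larger constant in place of $c$.
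\end{proof}

\subsection{Arbitrary type 2 complexes}

\begin{thm}\label{thm:parabola}
Let $X$ have type 2, let $Y$ be bounded below, and let $x\in\pi_*(Y\s X)$ be exotic. There is a $c>0$ such that $c\sqrt k\le\fil_E(v^kx)=o(k)$ for large $k$.
\end{thm}

\begin{proof}
The upper bound is Corollary~\ref{cor:sublinear}. For the lower bound we may take $E=BP$, by \eqref{eq:fils}. We omit suspensions and write $G=G_s^{BP}$.

Let $\gamma\colon\br V\to S$ be the fiber of $\iota$. Then $K(2)_*\gamma=0$, so Lemma~\ref{lem:nil} gives an $m$ with $\gamma^{\s m}\s v^m=0$. By Lemma~\ref{lem:unbdd}, after multiplying $x$ by a power of $v$ we may assume that it lifts to $(\br{BP}^{s_0})^{\s m}\s Y\s X$. It then lifts to $W^{\s m}\s Y\s X$ for a finite skeleton $W$ of $\br{BP}^{s_0}$. Let $\omega\colon W\to S$ be the natural map.

Both $W$ and $DW$ are suspensions of sparse spectra, and $\iota\omega\in\pi_0(DW\s V)$ dies $E(2)$-locally. So Proposition~\ref{prop:test} applies to $\iota\omega$. The self-maps of $V$ and of $X$ have a common iterate on $V\s X$. There is therefore an $n=O(s^2)$ for which the composite
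\begin{equation}\label{eq:null}
W\s X\xrightarrow{\omega\s v^n}X\to V\s X\to G\s V\s X
\end{equation}
is null.

The spectrum $G$ has a filtration with $s$ layers, each of them a $BP$-module. Hence $\br{BP}^s\s G\to G$ is null, and $S\s G\to G\s G$ is split injective. Smashing \eqref{eq:null} with $G$ now shows that
\[ W\s X\s G\xrightarrow{\omega\s v^n\s1}X\s G\to V\s X\s G \]
is null. The first map thus lifts to $\br V\s X\s G$.

Applying this lift $m$ times, we find that $\omega^{\s m}\s v^{mn}\s1_G$ factors through $\gamma^{\s m}\s1_X\s1_G$. Consequently $\omega^{\s m}\s v^{mn+m}\s1_G$ is null. So $v^{mn+m}x$ dies in $G\s Y\s X$, which means that it has filtration at least $s$. Since $m$ does not depend on $s$, we have $mn+m=O(s^2)$.
\end{proof}

\subsection{The vanishing curve}

\begin{thm}\label{thm:curve}
There are a connective finite spectrum $K$ and a $c>0$ with the following property. For all large $n$, some nonzero class of $\pi_iK$ with $i\le n$ has Adams--Novikov filtration at least $c\sqrt n$. In particular $f(n)\ge c\sqrt n$.
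\end{thm}

\begin{proof}
Let $K$ be a connective suspension of the spectrum $W\s X$ of Lemma~\ref{lem:exist}. Apply Theorem~\ref{thm:parabola} to its exotic class $x$. The stems of the classes $v^kx$ form an arithmetic progression.
\end{proof}

\begin{cor}\label{cor:sphere}
There is a $c>0$ such that, for each large $n$, the Adams--Novikov spectral sequence of the sphere contains one of the following in a stem at most $n$: a nonzero class of $E_\infty$ of filtration at least $c\sqrt n$, or the target of a nonzero differential of length at least $c\sqrt n$.
\end{cor}

\begin{proof}
Suppose that in these stems $E_\infty$ lies in filtrations less than $r$, and that no differential of length greater than $r$ arrives. Then $\br{BP}^{s+r}\to\br{BP}^s$ is zero on $\pi_i$ for all $s$ and all $i\le n$. Indeed, a nonzero class in the image would die in $\pi_iS$, and would thereby define a longer differential.

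If the spectrum $K$ of Theorem~\ref{thm:curve} has $m$ cells, induction over the cells shows that $\br{BP}^{mr}\s K\to K$ is zero on $\pi_i$ for $i\le n$. That theorem now bounds $mr$ below by a multiple of $\sqrt n$.
\end{proof}

\section{Applications to the $\tmf$-resolution}\label{sec:tmf}

\subsection{Unbounded torsion}

\begin{thm}\label{thm:torsion}
Let $X$ be a type 2 complex.
\begin{enumerate}
\item For all sufficiently large finite $r$, the $E_r$-page of the $E$-resolution of $X$ has $v$-torsion of unbounded order. For $X=Z$ and $E=\tmf$ this holds for all finite $r\ge2$.
\item For some finite $W$, the $E_\infty$-page of the $E$-resolution of $W\s X$ has $v$-torsion of unbounded order.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $r$. We first show that there are no $b$ and $s_1$ with $v^bE_r^{s,*}=0$ for all $s\ge s_1$. Suppose that there are, with $s_1\ge s_0+r$. By Lemmas~\ref{lem:exist} and~\ref{lem:unbdd}, there is an exotic class $x$ of $F_{s_0}=\br E^{s_0}\s X$ which lifts to $F_{s_1}$. Repeated use of Lemma~\ref{lem:jump} lifts $v^{bk}x$ to $F_{s_1+k}$. So $v^{bk}x$ has filtration at least $k$ as a class of $\br E^{s_0}\s X$. This contradicts Corollary~\ref{cor:sublinear}.

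For (1), it remains to see that $E_r^{s,*}$ consists of $v$-torsion when $s$ is large. Inverting $v$ gives the $E$-resolution of $LX$, and $\br E^{s_0}\s LX\to LX$ is null. Hence $v^{-1}E_r^{s,*}=0$ for $r>s_0$ and $s\ge s_0$. For $Z$ and $\tmf$, already $v^{-1}E_2^{s,*}=0$ for $s\ge5$ \cite[Sec.~8.5]{BBBCX}.

For (2), take an exotic class $x$ of $W\s X$ from Lemma~\ref{lem:exist}. The function $k\mapsto\fil_E(v^kx)$ is nondecreasing, unbounded, and $o(k)$. Its maximal intervals of constancy are therefore finite, but of unbounded length. The class of $E_\infty$ at the start of such an interval has torsion order equal to the length of the interval.
\end{proof}

\subsection{The vanishing line}

Let $p=2$. The cofiber $A_2$ of the $v_2^1$-self map of $Z$ has cohomology free of rank one over $A(2)$, and $H^*Z\cong A(2)/\!\!/E[Q_2]$ as an $A(2)$-module \cite{BE}. In particular $Z$ is admissible, and there is a short exact sequence
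\begin{equation}\label{eq:A2}
0\to H_*Z\to H_*A_2\to\Sigma^7H_*Z\to0.
\end{equation}
Hopkins, Palmieri, and Smith \cite[Thm.~1.2]{HPS} showed that having a vanishing line of a given slope on some finite page is a thick condition on complete spectra. We use this both for $\tmf$ and for $H\FF_2$. The comparison with $A_2$ below follows \cite[Sec.~7.3]{BBBCX}. The gain in slope comes from the factor $T$.

\begin{thm}\label{thm:line}
For every 2-local type 2 complex $X$ there are $r$ and $c$ such that the $\tmf$-resolution of $X$ satisfies
\[ E_r^{s,t}=0\quad\text{for}\quad s>\frac{t-s}{14}+c. \]
The slope $1/14$ cannot be lowered for any $X$ or any finite $r$.
\end{thm}

\begin{proof}
It suffices to find the line for one type 2 complex. We take $U=Z\s\Phi\s T$, and put $U'=A_2\s\Phi\s T$.

The layers of the $\tmf$-tower of $U$ are $\tmf_1(3)$-modules, and its maps become null after smashing with $\tmf_1(3)$. So the $\tmf$-resolution and the $B$-resolution of $U$ have the same $E_2$-page. Since $\br{\tmf}$ begins in dimension 7,
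\begin{equation}\label{eq:conn}
E_2^{s,t}=0\quad\text{for }t<8s.
\end{equation}

We now use the notation of Proposition~\ref{prop:goodevil} for $U$. By part (3) of that proposition and Lemma~\ref{lem:T}, the cohomology of $\mc P/\mc P_0$ is that of $\Gamma/v_2$ with connective coefficients. As $|t_4|=30$, it vanishes for $t<30s$.

The modules $H_*(\br B^s\s U')$ are $\Lambda$-free. Let $\mc P'$ be the complex of their primitives, which are the images of $Q_0Q_1Q_2$. Its cohomology is the classical Adams $E_2$-page of $U'$, because $B\s U'$ is a wedge of mod 2 Eilenberg--MacLane spectra. The long exact sequence of $\Ext_\Lambda$ associated with \eqref{eq:A2} gives an exact sequence of complexes
\begin{equation}\label{eq:ses}
0\to\mc P\to\mc P'\to\Sigma^7\mc P_0\to0.
\end{equation}
Its connecting maps identify each complex $\mc F^a/\mc F^{a+1}$, for $a\ge1$, with $\Sigma^{6a}\mc P/\mc P_0$. It follows that
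\begin{equation}\label{eq:iso}
E_2^{s,t}\cong H^{s,t}(\mc P)\cong H^{s,t}(\mc P_0)\quad\text{for }t<30(s-1).
\end{equation}

The Milnor basis elements $P^i_j$ with $i<j$ and degree less than 15 are $P^0_1$, $P^0_2$, $P^1_2$, $P^0_3$, and $P^1_3$. The first four lie in $A(2)$, so they have no homology on $H^*A_2$. The last is dual to $t_3$. It has no homology on $H^*T$, since $H_*T$ is cofree over the quotient $\FF_2[t_3]/(t_3^2)$ of $\sigma_3/v_2$. Filtering the other smash factors by cells, we see that none of the five has homology on $H^*U'$. The Anderson--Davis vanishing theorem \cite{AD} then gives a $c'$ with $H^{s,t}(\mc P')=0$ for $t<15s-c'$.

For a large constant $c''$, the connecting map of \eqref{eq:ses} and the isomorphisms \eqref{eq:iso} thus give injections
\[ E_2^{s,t}\hookrightarrow E_2^{s+1,t+7}\quad\text{for }t<15s-c''. \]
The target lies in the same range, so we may iterate until \eqref{eq:conn} applies. Hence $E_2^{s,t}=0$ for $t-s<14s-c''$, as required.

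Finally, suppose that some type 2 complex had a line of smaller slope on a finite page. Then so would $A_2$. From $E_2$ on, the $\tmf$-resolution of $A_2$ is its classical Adams spectral sequence, because $\tmf\s A_2\simeq H\FF_2$. The complex $A_2$ has type exactly 3: it has dimension 23, so its cells in dimensions 9 through 14 survive the Atiyah--Hirzebruch spectral sequence for $K(3)$. Every type 3 complex would therefore have a classical vanishing line of slope less than $1/14$ on a finite page.

However, Hopkins and Smith construct a type 3 complex $X'$ with a $v_3$-self map of degree $14n$ and classical Adams filtration at least $n$, for some $n>0$ \cite[Sec.~4]{HS}. Its iterates are nonzero classes of $\pi_*(DX'\s X')$ which eventually lie above any such line.
\end{proof}

\end{document}
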